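\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,stmaryrd}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\inc}[1]{\llbracket #1\rrbracket}
\numberwithin{equation}{section}

\title{Soliton resolution for the equivariant Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The method of channels of energy has given the soliton resolution for several semilinear wave equations, some of which were introduced as simplified versions of the Skyrme model. We treat the Skyrme model itself, in equivariant symmetry. Any data of finite energy, whatever its size and degree, generates a unique global solution, which decouples into the Skyrmion of that degree and a free wave. Each free wave is radiated by exactly one solution of each degree. For compactly supported perturbations of the Skyrmion, of any size, we also prove the $t^{-5}$ law of relaxation predicted by Bizo\'n, Chmaj and Rostworowski.
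\end{abstract}

\maketitle

\section{Introduction and results}

This article concerns the equivariant Skyrme equation \cite{Sk61} in three space dimensions:
\begin{equation}\label{Sk}
(r^2+2\sin^2\psi)(\pa_t^2\psi-\pa_r^2\psi)-2r\pa_r\psi+\sin(2\psi)\Big(1+(\pa_t\psi)^2-(\pa_r\psi)^2+\frac{\sin^2\psi}{r^2}\Big)=0 .
\end{equation}
It governs the maps $(t,x)\mapsto(\cos\psi,\frac xr\sin\psi)\in\mathbb S^3$, where $r=|x|$. The coupling constant has been fixed by a rescaling. The energy is
\begin{gather*}
E(\psi_0,\psi_1)=\int_0^\infty\Big(\frac12g(r,\psi_0)\big(\psi_1^2+(\psi_0')^2\big)+U(r,\psi_0)\Big)dr,\\
g(r,y)=r^2+2\sin^2y,\qquad U(r,y)=\sin^2y+\frac{\sin^4y}{2r^2}.
\end{gather*}
If it is finite, $\psi_0$ has limits in $\pi\ZZ$ at $0$ and at $\infty$. We denote by $\EEE_n$ the set of data of finite energy and degree $n\in\ZZ$, that is, with $\psi_0(0)=0$ and $\psi_0(\infty)=n\pi$. Each $\EEE_n$ contains exactly one static solution $Q_n$, the Skyrmion (Proposition \ref{pr:static}).

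According to the soliton resolution conjecture, every solution of degree $n$ should relax to $Q_n$ by emitting a free wave. For the energy critical wave equation, the corresponding statement was proved in the radial case by channels of energy in three dimensions \cite{DKM13}, in odd dimensions \cite{DKM23}, and in six dimensions \cite{CDKM6} using the estimates of \cite{CDKM}. All dimensions $N\geq4$ are covered in \cite{JL23}. Without symmetry, see \cite{DJKM17} and the recent preprint \cite{CHS26}.

Equation \eqref{Sk} is quasilinear, and the same question has so far been studied mainly on two semilinear substitutes. For equivariant wave maps outside a ball \cite{BCM12}, the resolution was proved in \cite{KLS14,KLLS15}. For the Adkins--Nappi model it was proved in \cite{LR19}, assuming a bound on a critical norm which the energy does not control.

For \eqref{Sk} itself, smooth solutions are global \cite{Li21,GG18}, small solutions of degree zero scatter \cite{GNR12}, and $Q_1$ is linearly stable \cite{CDSS17}. The relaxation to $Q_1$ was investigated numerically and by formal expansions in \cite{BCR07}. To our knowledge, neither the nonlinear asymptotic stability of $Q_1$ nor the scattering of large solutions of degree zero had been proved.

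To state the results, fix $n$, write $Q=Q_n$, and measure the distance from $\psi$ to $Q$ by
\begin{equation}\label{defw}
w=\int_{Q(r)}^{\psi}\sqrt{g(r,y)}\,dy,\qquad \pa_tw=\sqrt{g(r,\psi)}\,\pa_t\psi .
\end{equation}
Let $\HHH$ be the completion of $C_c^\infty(0,\infty)^2$ for the norm
$$
\|(w_0,w_1)\|_{\HHH}^2=\int_0^\infty\Big(w_1^2+(w_0')^2+\frac{2w_0^2}{r^2}\Big)dr .
$$
The formulas \eqref{defw} identify $\EEE_n$ with $\HHH$ (Lemma \ref{L:energy}), and we give $\EEE_n$ the resulting topology. A \emph{solution} is a function $\psi$ such that $(\psi,\pa_t\psi)$ is continuous with values in $\EEE_n$, and which satisfies the divergence form \eqref{Skdiv} of \eqref{Sk} in the sense of distributions for $r>0$. A \emph{free wave} is a solution in $C(\RR,\HHH)$ of
\begin{equation}\label{FW}
\pa_t^2w_L+L_0w_L=0,\qquad L_0=-\pa_r^2+\frac2{r^2}.
\end{equation}
Equivalently, $w_L/r^2$ is a radial solution of finite energy of the wave equation on $\RR^{1+5}$. Also equivalently, $\psi_L=w_L/r$ solves the linearisation of \eqref{Sk} at a constant map. We write $\vec w=(w,\pa_tw)$.

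\begin{theorem}[Soliton resolution]\label{th:resolution}
Let $n\in\ZZ$ and $(\psi_0,\psi_1)\in\EEE_n$. Equation \eqref{Sk} has a unique solution $\psi$ with this initial data. It is global, its energy is conserved, and there is a free wave $w_L$ such that
\begin{equation}\label{scattering}
\lim_{t\to+\infty}\|\vec w(t)-\vec w_L(t)\|_{\HHH}=0,\qquad E(\psi_0,\psi_1)=E(Q_n,0)+\frac12\|\vec w_L(0)\|_{\HHH}^2 .
\end{equation}
In the original variables, $\psi=Q_n+\psi_L+\eps$ with
\begin{equation}\label{scatteringpsi}
\lim_{t\to+\infty}\int_0^\infty\Big(r^2(\pa_t\eps)^2+r^2(\pa_r\eps)^2+\eps^2\Big)dr=0 .
\end{equation}
\end{theorem}

No smallness, extra regularity or a priori bound is assumed. The same holds as $t\to-\infty$. The second result says that the radiation is a complete set of coordinates for the flow.

\begin{theorem}[Asymptotic completeness]\label{th:complete}
For every $n\in\ZZ$, the map $(\psi_0,\psi_1)\mapsto\vec w_L(0)$ is a homeomorphism from $\EEE_n$ onto $\HHH$. It conjugates the flow of \eqref{Sk} to that of \eqref{FW}.
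\end{theorem}

The last result gives the rate of relaxation. Let $\varphi_n$ be the solution of the static equation linearised at $Q_n$ which vanishes at $r=0$ and satisfies $\varphi_n(r)\sim r$ as $r\to\infty$. It exists by Proposition \ref{pr:static}.

\begin{theorem}[Late time tail]\label{th:tail}
Let $(\psi_0,\psi_1)\in\EEE_n$ coincide with $(Q_n,0)$ for large $r$. Then the radiation field $f(\sigma)=\lim_{r\to\infty}r\big(\psi(r+\sigma,r)-n\pi\big)$ exists and belongs to $L^3(\RR)$, and for every $r>0$
$$
\lim_{t\to+\infty}t^5\big(\psi(t,r)-Q_n(r)\big)=-\frac{64}{9}\Big(\int_{\RR}f(\sigma)^3d\sigma\Big)\varphi_n(r).
$$
\end{theorem}

\begin{remark}
The exponent $5$ and the cubic expression of the coefficient were predicted in \cite{BCR07}, by perturbation theory and numerical simulation. Theorem \ref{th:tail} shows that the law is exact for large data and in every degree, once $f$ is taken to be the radiation field of the nonlinear solution.
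\end{remark}

\begin{remark}
The change of unknown \eqref{defw} is, up to normalisation, that of Li \cite{Li21}, who found that it leads to a semilinear equation in five dimensions. We use the exact formula \eqref{defV} to see that this equation is subcritical with respect to the energy.

Extracting a non-radiative limit and proving that it is static is the strategy of \cite{DKM13,KLS14}. Non-radiative solutions were also studied in \cite{CDKMclass}. Here the exterior energy inequalities are replaced by an identity, derived from the translation representation of Lax and Phillips \cite{LP67}.

The existence of the Skyrmions, and uniqueness in degree one, are classical \cite{KL83,MT91}. We give a short proof of uniqueness and non-degeneracy which works in all degrees. Nothing is claimed here about non-equivariant solutions or about the model with a mass term.
\end{remark}

Section \ref{sec:free} collects the linear estimates, and Section \ref{sec:static} studies the static solutions. Theorem \ref{th:resolution} is proved in Section \ref{sec:resolution}, its main step being the rigidity Lemma \ref{L:rigidity}. Theorems \ref{th:complete} and \ref{th:tail} are proved in Sections \ref{sec:complete} and \ref{sec:tail}. Two computations are postponed to Appendix \ref{A}.

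\section{Notations and estimates for free waves}\label{sec:free}

Implicit constants may depend on $n$ and on a bound for the energy. We set $\langle r\rangle=(1+r^2)^{1/2}$ and
$$
b(r)=\min(r^{-3/2},r^{-3}),\qquad\text{so that}\qquad\int_0^\infty r\,b(r)\,dr<\infty .
$$
Elements of $\HHH$ satisfy $|w_0(r)|\leq r^{1/2}\|w_0'\|_{L^2}$. For an interval $I$, we use norms in which time is integrated first:
\begin{gather*}
\|w\|_{X(I)}=\sup_{t\in I}\|\vec w(t)\|_{\HHH}+\operatorname*{ess\,sup}_{r>0}\Big(\frac1r\|w(\cdot,r)\|_{L^2(I)}+\|\pa_tw(\cdot,r)\|_{L^2(I)}\Big),\\
\|F\|_{Y(I)}=\int_0^\infty\|F(\cdot,r)\|_{L^2(I)}\,dr .
\end{gather*}
Then
\begin{equation}\label{bw}
\|bw\|_{Y(I)}\leq\nu(|I|)\,\|w\|_{X(I)},\qquad \nu(T)=\int_0^\infty b(r)\min\big(r,\sqrt{Tr}\big)\,dr .
\end{equation}
The function $\nu$ is bounded, and tends to $0$ as $T\to0$.

We introduce
$$
\AAA f(r)=f(r)-\int_r^\infty f(\rho)\frac{d\rho}{\rho},\qquad \alpha=\AAA\pa_tw,\qquad\beta=\frac1r\pa_r(rw).
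$$
The operator $\AAA$ is unitary on $L^2(0,\infty)$, since it multiplies $r^{-z}$ by $(z-1)/z$, which has modulus $1$ when $\operatorname{Re}z=\frac12$. Moreover $\|\AAA F\|_{Y(I)}\leq2\|F\|_{Y(I)}$, and
\begin{equation}\label{inverse}
\pa_tw=\alpha-\frac1r\int_0^r\alpha\,d\rho,\qquad w=\frac1r\int_0^r\rho\beta\,d\rho .
\end{equation}
We associate to $\vec w$ the function on the real line
$$
Z(t,x)=\alpha(t,|x|)+\operatorname{sgn}(x)\,\beta(t,|x|).
$$
The map $\vec w\mapsto Z$ is an isomorphism from $\HHH$ onto $L^2(\RR)$, with $\|Z\|_{L^2}^2=2\|\vec w\|^2_{\HHH}$.

\begin{lemma}[Transport form of the wave equation]\label{L:free}
Let $I$ be an interval containing $0$.

\textup{(i)} For $\vec w(0)\in\HHH$ and $F\in Y(I)$, the equation $\pa_t^2w+L_0w=F$ has a unique solution with $\vec w\in C(I,\HHH)$. It is given by
\begin{equation}\label{transport}
Z(t,x)=Z(0,x+t)+\int_0^t\AAA F(s,|x+t-s|)\,ds,
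\end{equation}
and it satisfies
\begin{equation}\label{XY}
\|w\|_{X(I)}\lesssim\|\vec w(0)\|_{\HHH}+\|F\|_{Y(I)},\qquad\|\vec w(t)\|_{\HHH}^2=\|\vec w(0)\|_{\HHH}^2+2\int_0^t\!\!\int_0^\infty F\,\pa_tw\,dr\,ds .
\end{equation}

\textup{(ii)} If $I$ is compact and $\vec w\in C(I,\HHH)$ solves the equation with $|F|\lesssim r^{1/2}b(r)$, then $bw\in Y(I)$.
\end{lemma}

\begin{proof}
We have $-L_0w=\pa_r\beta-\beta/r$, $\AAA(\pa_r\beta-\beta/r)=\pa_r\beta$ and $\pa_r\AAA f=\pa_rf+f/r$. The equation thus gives $\pa_t\beta=\pa_r\alpha$ and $\pa_t\alpha=\pa_r\beta+\AAA F$, that is,
\begin{equation}\label{transport2}
\pa_tZ-\pa_xZ=\AAA F(t,|x|),\qquad x\neq0 .
\end{equation}
Conversely, if $Z(0)$ and $F$ are test functions, then \eqref{transport} and \eqref{inverse} define a solution.

Take $x'=x+t-s$ as variable of integration in \eqref{transport}. By Minkowski's inequality, both $\|Z(t)\|_{L^2(\RR)}$ and $\|Z(\cdot,x)\|_{L^2(I)}$ are at most $\|Z(0)\|_{L^2}+4\|F\|_{Y(I)}$. With \eqref{inverse}, this gives the bound in \eqref{XY}. Existence and the energy identity follow by density. Uniqueness is the usual uniqueness of free waves of finite energy.

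For (ii), integrate \eqref{transport2} along the characteristics, in the direction of increasing $|x|$, up to an endpoint of $I$. This gives
$$
\|Z(\cdot,x)\|_{L^2(I)}\lesssim1+\int_{|x|}^\infty r^{1/2}b(r)\,dr\lesssim1+\big|\log|x|\big|,\qquad|x|\leq1 .
$$
By \eqref{inverse}, $\|w(\cdot,r)\|_{L^2(I)}\lesssim r(1+|\log r|)$ for $r\leq1$. Since also $|w|\lesssim r^{1/2}$, the result follows.
\end{proof}

By \eqref{transport} and \eqref{inverse}, the energy of a free wave in $\{r<R\}$ tends to $0$ as $t\to\infty$, for every $R$.

\section{Uniqueness and non-degeneracy of the Skyrmions}\label{sec:static}

\subsection{The change of unknown}
The left-hand side of \eqref{Sk} is
\begin{equation}\label{Skdiv}
\mathcal S(\psi)=\pa_t(g\,\pa_t\psi)-\pa_r(g\,\pa_r\psi)-\frac12\pa_yg\,\big((\pa_t\psi)^2-(\pa_r\psi)^2\big)+\pa_yU,
\end{equation}
where $g$, $U$ and their derivatives are evaluated at $(r,\psi)$. Let
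\begin{equation}\label{defV}
V(r,y)=\frac{h}{r^2}\Big(2-\frac hg+\frac{h^2}{2g^2}\Big),\qquad h=2\sin^2y,\quad g=r^2+h .
\end{equation}
Thus $0\leq V\leq4r^{-2}\sin^2y$, and $|\pa_hV|\lesssim r^{-2}$. The next two statements are proved in Appendix \ref{A}.

\begin{lemma}\label{L:change}
Let $\psi$ and $\tilde\psi$ be continuous and locally $H^1$, with $\mathcal S(\tilde\psi)=0$. Let $w=\int_{\tilde\psi}^\psi\sqrt{g(r,y)}\,dy$. Then
$$
\frac{\mathcal S(\psi)}{\sqrt{g(r,\psi)}}=\pa_t^2w+L_0w-\int_{\tilde\psi}^\psi V(r,y)\sqrt{g(r,y)}\,dy .
$$
\end{lemma}

\begin{claim}\label{Cl:bounds}
If $E(\psi_0,\psi_1)\leq E_0$, then $\psi_0$ has limits in $\pi\ZZ$ at $0$ and $\infty$. With constants depending only on $E_0$,
$$
|\psi_0(r)-\psi_0(0)|\lesssim r^{1/4}\ \ (r\leq1),\qquad|\psi_0(r)-\psi_0(\infty)|\lesssim r^{-1/2},\qquad\|\psi_0-\psi_0(\infty)\|_{L^2}\lesssim1 .
$$
\end{claim}

We shall use the following classical fact on ordinary differential equations. If $\bar V$ is continuous and $|\bar V|\lesssim b$, then near each of $0$ and $\infty$ the equation $L_0a=\bar Va$ has a basis of solutions equivalent to $r^2$ and $r^{-1}$. These equivalents can be differentiated, and the solution decaying at infinity is $r^{-1}+O(r^{-2})$.

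\subsection{Static solutions}

\begin{proposition}\label{pr:static}
For every $n\in\ZZ$, Equation \eqref{Sk} has exactly one static solution $Q$ in $\EEE_n$. It minimises $E$ on $\EEE_n$, and for some $q\in\RR$
\begin{equation}\label{asymptQ}
Q=O(r)\quad\text{as }r\to0,\qquad Q=n\pi+qr^{-2}+O(r^{-3})\quad\text{as }r\to\infty .
\end{equation}
Let $V_0(r)=V(r,Q(r))$ and $L=L_0-V_0$. The equation $La=0$ has no bounded solution on $(0,\infty)$ other than $0$.
\end{proposition}

Uniqueness and non-degeneracy will both come from the following observation.

\begin{claim}\label{Cl:system}
Let $m_{ij}\geq0$ be continuous on $(0,\ell)$, with $m_{21}>0$ almost everywhere, and $m_{22}\leq(\ell-y)^{-1}$ near $\ell$. Assume that
$$
\xi'=-m_{11}\xi-m_{12}\eta,\qquad\eta'=-m_{21}\xi-m_{22}\eta,
$$
that $\eta\to0$ as $y\to0$, and that $\eta=o(\ell-y)$ as $y\to\ell$. Then $\xi=\eta=0$.
\end{claim}

\begin{proof}
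Suppose first that $\xi\eta\geq0$ at some $y_0$, say $\xi(y_0)\geq0$ and $\eta(y_0)\geq0$. Then $\xi$ and $\eta$ are nonnegative and nonincreasing on $(0,y_0]$. Hence $\eta=0$ there, then $\xi=0$, and the solution vanishes.

Otherwise we may assume $\xi>0>\eta$ everywhere. Then $|\eta|'\geq-m_{22}|\eta|$, so that $|\eta|\gtrsim\ell-y$ near $\ell$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:static}]
\textbf{Step 1.} \emph{Existence and asymptotics}. A minimising sequence in $\EEE_n$ is bounded in $H^1_{\rm loc}(0,\infty)$. By Claim \ref{Cl:bounds}, a weak limit still has degree $n$. It is a minimiser by lower semicontinuity, and hence a static solution.

Let now $Q$ be any static solution in $\EEE_n$. By Lemma \ref{L:change} it is smooth on $(0,\infty)$. Apply this lemma with the constant solution $\tilde\psi=n\pi$. By Claim \ref{Cl:bounds}, for $r\geq1$ the function $a=\int_{n\pi}^Q\sqrt g\,dy$ is $O(r^{1/2})$ and solves $L_0a=\bar Va$, with $|\bar V|\lesssim b$. Hence $a=q/r+O(r^{-2})$ and $a'=O(r^{-2})$, with $q\neq0$ unless $Q$ is constant. In the same way, $\int_0^Q\sqrt g\,dy$ is $O(r^2)$ at the origin, and its derivative is $O(r)$. This gives \eqref{asymptQ}, as well as $Q'=O(1)$ at $0$ and $Q'=O(r^{-3})$ at $\infty$.

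\medskip
\noindent\textbf{Step 2.} \emph{A sign condition}. Let $S=\sin Q$ and $H=\frac12g(r,Q)(Q')^2-U(r,Q)$. By Step 1, $H=O(r^2)$ at $0$ and $H=O(r^{-4})$ at $\infty$. The equation gives
\begin{equation}\label{eqH}
rH'=-r^2(Q')^2+\frac{S^4}{r^2}=-\frac{2r^2}{g}H+\frac{2S^2(S^4-r^4)}{r^2g}.
\end{equation}
We claim that $H\geq0$.

At a point where $H<0$ and $|S|=r$, we have $g=3r^2$ and $U=\frac32r^2$. Thus $|Q'|<1$ and $(|S|-r)'<0$ there. On an interval where $H<0$, the function $|S|-r$ can therefore only pass from positive to negative values.

Suppose that $H(r_0)<0$. If $|S(r_0)|\leq r_0$, then for $r\geq r_0$, and as long as $H<0$, we have $|S|\leq r$. Then \eqref{eqH} gives $(r^2H)'\leq0$. Hence $H\leq-cr^{-2}$ on $[r_0,\infty)$ with $c>0$, which is false. If $|S(r_0)|>r_0$, then for $r\leq r_0$, and as long as $H<0$, we have $|S|>r$ and $H'>0$. Hence $H\leq H(r_0)$ on $(0,r_0]$, which is false as well.

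If $Q'$ vanishes at a point, $H\geq0$ forces $S=0$ there, and $Q$ is constant. The case $n=0$ is settled, since then $Q=0$ and $L=L_0$. By symmetry we may assume $n\geq1$, and then $Q'>0$.

\medskip
\noindent\textbf{Step 3.} \emph{Uniqueness}. Take $y=Q\in(0,n\pi)$ as the independent variable, and $s=\log r$ and $H$ as the unknowns. With $S=\sin y$, we have $rQ'=P$, where
$$
P(y,s,H)^2=\frac{r^2(2H+2S^2)+S^4}{r^2+2S^2}.
$$
By \eqref{eqH},
\begin{equation}\label{system}
\frac{ds}{dy}=\frac1P,\qquad\frac{dH}{dy}=-P+\frac{S^4}{r^2P}.
\end{equation}
Now $P^2$ is the mean of $2H+2S^2$ and $S^2/2$, with weights $r^2$ and $2S^2$. In the region $H\geq0$, it follows that $P^2\geq S^2/2$, and that $P$ is nondecreasing in $s$ and in $H$. Both right-hand sides in \eqref{system} are thus nonincreasing in $s$ and in $H$. The $s$-derivative of the second one is negative when $S\neq0$. Moreover, as $r\to\infty$, uniformly in $H\geq0$,
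$$
\pa_H\Big(P-\frac{S^4}{r^2P}\Big)=\Big(1+\frac{S^4}{r^2P^2}\Big)\frac{r^2}{gP}\leq\frac{1+o(1)}{\sqrt2\,|S|}.
$$

Let $(s_1,H_1)$ and $(s_2,H_2)$ correspond to two static solutions of degree $n$. On the segment joining them we have $H\geq0$ and $P>0$. Hence $\xi=s_1-s_2$ and $\eta=H_1-H_2$ solve a system as in Claim \ref{Cl:system}, with $\ell=n\pi$. By Step 1, $H_i\to0$ as $y\to0$. Since $q\neq0$, we also have $H_i=O((n\pi-y)^2)$ as $y\to n\pi$. The two solutions coincide.

\medskip
\noindent\textbf{Step 4.} \emph{Non-degeneracy}. Let $a$ be a bounded solution of $La=0$. By Lemma \ref{L:change}, $\varphi=a/\sqrt{g(r,Q)}$ solves the static equation linearised at $Q$. Furthermore $|\varphi|+r|\varphi'|$ is $O(r)$ at $0$ and $O(r^{-2})$ at $\infty$. The corresponding variations of $s$ and $H$ at fixed $y$ are
$$
\xi=-\frac\varphi P,\qquad\eta=gQ'\varphi'+\Big(\frac12\pa_yg\,(Q')^2-\pa_yU+P-\frac{S^4}{r^2P}\Big)\varphi .
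$$
They solve the linearisation of \eqref{system}. Using $P^2\geq S^2/2$, we find that $\eta=O(r^2)$ at $0$ and $\eta=O(r^{-4})$ at $\infty$. Claim \ref{Cl:system} gives $\varphi=0$.
\end{proof}

\section{Soliton resolution}\label{sec:resolution}

\subsection{The Cauchy problem in the energy space}
Define $\Psi(r,s)$ by $\int_{Q(r)}^{\Psi}\sqrt g\,dy=s$, and let
$$
N(r,s)=\int_0^sV(r,\Psi(r,s'))\,ds' .
$$
By Lemma \ref{L:change}, Equation \eqref{Sk} is equivalent to
\begin{equation}\label{NLW}
\pa_t^2w+L_0w=N(r,w).
\end{equation}
Since $\sqrt g\geq\max(r,\sqrt2|\sin y|)$, we have
\begin{equation}\label{bdPsi}
|\pa_s\Psi|\leq\frac1r,\qquad|\sin^2\Psi-\sin^2Q|\leq\sqrt2\,|s| .
\end{equation}
With \eqref{defV} and \eqref{asymptQ}, this gives $0\leq V_0\lesssim\langle r\rangle^{-6}$ and
\begin{equation}\label{bdN}
0\leq\pa_sN\leq C_K\,b(r)\quad\text{if }|s|\leq Kr^{1/2},\qquad\qquad|\pa_sN-V_0|\lesssim\frac{|s|}{r^2}.
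\end{equation}

\begin{lemma}\label{L:energy}
The map \eqref{defw} is a bijection from $\EEE_n$ onto $\HHH$, and the norm $\|(w_0,w_1)\|_{\HHH}$ is bounded in terms of $E(\psi_0,\psi_1)$. Moreover
\begin{equation}\label{energy}
E(\psi_0,\psi_1)=E(Q,0)+\frac12\|(w_0,w_1)\|_{\HHH}^2-\int_0^\infty\!\!\int_0^{w_0(r)}N(r,s)\,ds\,dr .
\end{equation}
In particular $L\geq0$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{derw}
w_0'=\sqrt{g(r,\psi_0)}\,\psi_0'-\sqrt{g(r,Q)}\,Q'+\int_Q^{\psi_0}\frac{r}{\sqrt g}\,dy,
\end{equation}
and the last term is at most $|\psi_0-Q|$ in absolute value. Since $w_0(0)=0$, Claim \ref{Cl:bounds} and Hardy's inequality give the bound in $\HHH$.

Conversely, let $(w_0,w_1)\in\HHH$ and $\psi_0=\Psi(r,w_0)$. By \eqref{bdPsi}, $|\psi_0-Q|\leq|w_0|/r$ and $U(r,\psi_0)\lesssim U(r,Q)+w_0^2/r^2$. With \eqref{derw}, we see that $E$ is finite and is continuous on $\HHH$. The degree is $n$, because $w_0\to0$ at $0$ and $w_0/r\to0$ at $\infty$.

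For $w_0\in C_c^\infty$, both sides of \eqref{energy} have the same derivative along the path $\theta w_0$, by Lemma \ref{L:change}. The general case follows by density. Finally $L\geq0$, since $Q$ is a minimiser.
\end{proof}

By \eqref{bw}, \eqref{XY} and \eqref{bdN}, the Duhamel map of \eqref{NLW} is a contraction on a ball of $X(I)$, as soon as $|I|$ is small in terms of $\|\vec w(0)\|_{\HHH}$. Any solution satisfies $N\in Y(I)$ on compact intervals, by Lemma \ref{L:free} (ii). It therefore belongs to $X(I)$, and uniqueness follows. The second formula in \eqref{XY} and Fubini's theorem show that \eqref{energy} is conserved.

By Lemma \ref{L:energy}, all solutions are thus global and bounded in $\HHH$. Their $X(I)$ norm is bounded in terms of $|I|$ and of the energy. The flow is locally Lipschitz on $\HHH$, and has unit speed of propagation.

\subsection{Rigidity of non-radiative solutions}
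The identity \eqref{nonrad} below expresses that $w$ neither receives nor emits radiation.

\begin{lemma}[Rigidity]\label{L:rigidity}
Let $w$ be continuous on $\RR\times(0,\infty)$, with $\vec w\in L^\infty(\RR,\HHH)$. Assume that $w$ solves \eqref{NLW} in the sense of distributions and that, with $M=\AAA N(r,w)$,
\begin{equation}\label{nonrad}
\beta(t,r)=\frac12\int_{\RR}M(t+\tau,r+|\tau|)\,d\tau .
\end{equation}
Then $w=0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{Decay}. All the estimates in this step are for $r\geq1$ and are uniform in $t$. Assume that $|w|\lesssim r^\gamma$ for some $\gamma\leq\frac12$. Then \eqref{bdN} gives $|N|+|M|\lesssim r^{\gamma-3}$, and \eqref{nonrad} gives
$$
|\pa_r(rw)|=|r\beta|\lesssim r^{\gamma-1}.
$$
The assumption holds for $\gamma=\frac12$. Integrating from $r=1$, it holds for $\gamma=-\frac12$, and then for $\gamma=-1$. Consequently $|N|\lesssim r^{-4}$, $|\beta|\lesssim r^{-3}$, and $rw(t,r)$ converges uniformly, as $r\to\infty$, to a bounded function $c(t)$.

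\medskip
\noindent\textbf{Step 2.} \emph{The function $c$ is constant}. Equation \eqref{NLW} reads
$$
\pa_t^2(rw)=\pa_r(r\beta)-2\beta+rN .
$$
We test it against $\zeta(t)R^{-1}\chi(r/R)$, where $\zeta\in C_c^\infty(\RR)$, $\chi\in C_c^\infty(1,2)$ and $\int\chi=1$. Letting $R\to\infty$ yields $c''=0$. Being bounded, $c$ is constant.

\medskip
\noindent\textbf{Step 3.} \emph{The solution is static}. Fix $t_*\in\RR$, and let
$$
m(r)=\sup_{t\in\RR,\ \rho\geq r}\rho\,|w(t+t_*,\rho)-w(t,\rho)| .
$$
This is finite for all $r>0$, and tends to $0$ at infinity by Step 2. Since $b\leq r^{-3}$, the increments in time of $N$ and of $M$ are $O(r^{-4}m(r))$. By \eqref{nonrad}, that of $\beta$ is $O(r^{-3}m(r))$. Integrating $\pa_r(rw)=r\beta$ from infinity, we obtain
$$
m(r)\leq C\int_r^\infty\frac{m(\rho)}{\rho^2}\,d\rho,\qquad r>0 .
$$
By Gronwall's lemma, $m=0$. Hence $\Psi(r,w)$ is a static solution in $\EEE_n$, and Proposition \ref{pr:static} gives $w=0$.
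\end{proof}

\subsection{Proof of Theorem \ref{th:resolution}}
Let $w$ be a solution of \eqref{NLW}, and $M=\AAA N(r,w)$. By \eqref{bdN}, $|M|\lesssim r^{-5/2}$ for all $r>0$.

\medskip
\noindent\textbf{Step 1.} \emph{The radiation}. By \eqref{transport}, the limit $Z^+(\sigma)=\lim_{t\to\infty}Z(t,\sigma-t)$ exists for almost every $\sigma$. By Fatou's lemma, $Z^+\in L^2(\RR)$. Let $w_L$ be the free wave represented by $Z^+(t+x)$. For $t,r>0$,
\begin{equation}\label{inout}
\begin{aligned}
Z(t,r)&=Z(0,t+r)+\int_0^tM(t-\tau,r+\tau)\,d\tau,\\
Z(t,-r)&=Z^+(t-r)-\int_0^\infty M(t+\tau,r+\tau)\,d\tau .
\end{aligned}
\end{equation}

\medskip
\noindent\textbf{Step 2.} \emph{Local convergence}. Let $t_j\to\infty$. By the bound in $\HHH$ and Ascoli's theorem, a subsequence of $w(t_j+\cdot)$ converges locally uniformly on $\RR\times(0,\infty)$. The limit $w_\infty$ solves \eqref{NLW} and is bounded in $\HHH$.

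Subtract the two lines of \eqref{inout} at time $t_j+t$. The left-hand side is $2\beta(t_j+t,r)$. The terms $Z(0,t_j+t+r)$ and $Z^+(t_j+t-r)$ tend to $0$ in $L^2_{\rm loc}$, and the integrals pass to the limit by dominated convergence. Thus $w_\infty$ satisfies \eqref{nonrad}, and vanishes by Lemma \ref{L:rigidity}. We have proved that $w(t,r)\to0$ as $t\to\infty$, for every $r>0$.

On a time interval of length $T$, the $L^2$ norm of $N(r,w(\cdot,r))$ is at most $C_T\,rb(r)$. By dominated convergence,
\begin{equation}\label{Nsmall}
\lim_{t\to\infty}\|N(r,w)\|_{Y([t-T,t])}=0\qquad\text{for all }T>0 .
\end{equation}

\medskip
\noindent\textbf{Step 3.} \emph{Strong convergence}. Let $\Xi(t,x)=Z(t,x)-Z^+(t+x)$. The integrals in \eqref{inout} are $O(r^{-3/2})$, so that
$$
\limsup_{t\to\infty}\|\Xi(t)\|_{L^2(|x|>R)}\lesssim\frac1R .
$$
For $|x|<R$, use \eqref{transport} between the times $t-2R$ and $t$, and note that $x+2R>R$. This gives
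$$
\|\Xi(t)\|_{L^2(|x|<R)}\leq\|\Xi(t-2R)\|_{L^2(x>R)}+4\|N(r,w)\|_{Y([t-2R,t])} .
$$
By \eqref{Nsmall}, $\limsup\|\Xi(t)\|_{L^2}\lesssim1/R$ for every $R$. This is the first statement in \eqref{scattering}. The second follows from \eqref{energy}, whose last term tends to $0$ by dominated convergence.

\medskip
\noindent\textbf{Step 4.} \emph{The original variables}. Let $e=w-r(\psi-Q)=\int_Q^\psi(\sqrt g-r)\,dy$. Using \eqref{derw} and $0\leq1-r/\sqrt g\lesssim\langle r\rangle^{-2}$, we find
$$
|\pa_te|+|\pa_re|+\frac{|e|}r\lesssim\frac{1}{\langle r\rangle^{2}}\Big(|\pa_tw|+|\pa_rw|+\frac{|w|}r\Big)+\sqrt{g(r,Q)}\,|Q'|\,\bigg|\frac r{\sqrt{g(r,Q)}}-\frac r{\sqrt{g(r,\psi)}}\bigg| .
$$
The first term on the right tends to $0$ in $L^2$, since the local energy of $w$ does. The second tends to $0$ in $L^2$ by dominated convergence. As $r\eps=w-w_L-e$, this proves \eqref{scatteringpsi}.\qed

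\section{Asymptotic completeness}\label{sec:complete}

We first extend \eqref{XY} to the equation linearised at the Skyrmion. The argument is the usual one for Kato smoothing \cite{Ka66}.

\begin{lemma}[Linearised estimate]\label{L:linearised}
For any interval $I$ and any $t_0\in I$, the solutions of $\pa_t^2z+Lz=F$ satisfy
$$
\|z\|_{X(I)}\lesssim\|\vec z(t_0)\|_{\HHH}+\|F\|_{Y(I)},
$$
with a constant independent of $I$ and $t_0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{Reduction}. Subtract the free wave with the same data, and use \eqref{XY}, $\int rV_0\,dr<\infty$, time reversal and density. It then suffices to prove
\begin{equation}\label{smoothing}
\|z(\cdot,r)\|_{L^2(0,\infty)}\lesssim r\|F\|_Y
\end{equation}
when $\vec z(0)=0$ and $F\in C_c^\infty((0,\infty)^2)$.

The operator $L$ is self-adjoint and nonnegative. For $\operatorname{Im}\lambda>0$, the transform $\hat z=\int_0^\infty e^{i\lambda t}z\,dt$ is therefore $(L-\lambda^2)^{-1}\hat F$. Hence $\hat z=R_\lambda(V_0\hat z+\hat F)$, where $R_\lambda=(L_0-\lambda^2)^{-1}$ has the kernel
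$$
\frac1\lambda\Big(\frac{\sin\lambda r_<}{\lambda r_<}-\cos\lambda r_<\Big)\,e^{i\lambda r_>}\Big(\frac1{\lambda r_>}-i\Big),\qquad r_<=\min(r,r'),\quad r_>=\max(r,r').
$$
This kernel is continuous on $\{\operatorname{Im}\lambda\geq0\}$, equals $r_<^2/(3r_>)$ at $\lambda=0$, and is bounded by $C\min(r_<,|\lambda|^{-1})$. We shall prove that, uniformly in $\lambda$,
\begin{equation}\label{resolvent}
\sup_{r>0}\frac{|\hat z(r)|}r\lesssim\|\hat F\|_{L^1(0,\infty)} .
\end{equation}
Then \eqref{smoothing} follows from Plancherel's theorem on the lines $\operatorname{Im}\lambda=\eps$ and Minkowski's inequality.

\medskip
\noindent\textbf{Step 2.} \emph{Proof of \eqref{resolvent}}. If it fails, there are $a_j=R_{\lambda_j}(V_0a_j+F_j)$ with $\sup|a_j|/r=1$ and $\|F_j\|_{L^1}\to0$. The bound on the kernel gives $\|V_0a_j\|_{L^1}\gtrsim1$. By dominated convergence, no subsequence of $a_j$ tends to $0$ pointwise. In particular $\lambda_j$ is bounded.

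After extraction, $\lambda_j\to\lambda$ and $a_j/r$ converges weakly-$*$ in $L^\infty$. The equation then shows that $a_j$ converges pointwise to a function $a\neq0$ with $a=R_\lambda V_0a$. This function is bounded, vanishes at the origin, and solves $La=\lambda^2a$. There are three cases.

If $\operatorname{Im}\lambda>0$, then $a$ is an eigenfunction of $L$, which contradicts $L\geq0$. If $\lambda=0$, Proposition \ref{pr:static} is contradicted. If $\lambda\in\RR\setminus\{0\}$, then $(a,a')=c\,e^{i\lambda r}(1,i\lambda)+o(1)$ at infinity. The quantity $\operatorname{Im}(\bar aa')$ is constant and vanishes at the origin, so $c=0$. Since the potential is integrable at infinity, this forces $a=0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:complete}]
\textbf{Step 1.} \emph{A Lipschitz estimate for large times}. Let $G(w)=N(r,w)-V_0w$. Let $w^*$ be either a solution of \eqref{NLW} or a free wave. In both cases $\delta_T(r)=\sup_{t\geq T}|w^*(t,r)|$ tends to $0$ as $T\to\infty$, for each $r$.

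Let $I\subset[T,\infty)$ and $\eta\leq1$. Assume that $\vec w$ and $\vec{\tilde w}$ stay within $\eta$ of $\vec w^*$ in $\HHH$, on $I$. By \eqref{bdN},
\begin{equation}\label{Glip}
\|G(w)-G(\tilde w)\|_{Y(I)}\leq\eps\|w-\tilde w\|_{X(I)},\qquad\eps=C\int_0^\infty r\min\Big(b(r),\frac{\delta_T(r)+\eta r^{1/2}}{r^2}\Big)dr .
\end{equation}
By dominated convergence, $\eps$ is as small as we wish for $T$ large and $\eta$ small. If $w$ and $\tilde w$ solve \eqref{NLW}, Lemma \ref{L:linearised} then gives
\begin{equation}\label{twosided}
\|\vec w(t)-\vec{\tilde w}(t)\|_{\HHH}\approx\|\vec w(t')-\vec{\tilde w}(t')\|_{\HHH},\qquad t,t'\in I,
\end{equation}
with constants independent of $I$.

\medskip
\noindent\textbf{Step 2.} \emph{Continuity and injectivity}. Take for $w^*$ a solution. By \eqref{twosided} and a bootstrap argument, solutions which are close enough to $w^*$ at time $T$ stay within $\eta$ of it on $[T,\infty)$. Letting $t'\to\infty$ in \eqref{twosided} shows that the map $\vec w(0)\mapsto\vec w_L(0)$ is locally Lipschitz.

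Two solutions with the same radiation are within $\eta$ of each other for large times. By \eqref{twosided}, they coincide.

\medskip
\noindent\textbf{Step 3.} \emph{The inverse map}. Take for $w^*$ a free wave, and let $w_L$ be a free wave close to $w^*$. We look for $w=w_L+z$ on $I=[T,\infty)$, with
$$
\pa_t^2z+Lz=V_0w_L+G(w_L+z),\qquad\lim_{t\to\infty}\|\vec z(t)\|_{\HHH}=0 .
$$
By Lemma \ref{L:linearised}, solving the linear equation backwards from $+\infty$ defines a bounded operator from $Y(I)$ to $X(I)$. At $z=0$ the right-hand side is $N(r,w_L)$, and
$$
\|N(r,w_L)\|_{Y(I)}\lesssim\|bw^*\|_{Y(I)}+\|\vec w_L(0)-\vec w^*(0)\|_{\HHH} .
$$
This is small compared with $\eta$, if $T$ is large and $w_L$ is close enough to $w^*$. By \eqref{Glip}, the contraction principle gives a solution with $\|z\|_{X(I)}\leq\eta/2$. It extends to a global solution with radiation $w_L$. The map is thus onto, and \eqref{twosided} shows that its inverse is Lipschitz near $\vec w^*(0)$.

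The conjugation property follows from the uniqueness of $w_L$ in \eqref{scattering}.
\end{proof}

\section{The late time tail}\label{sec:tail}

\subsection{Preliminaries}
We write $\sigma=t-r$ and $v=t+r$. The retarded solution of $\pa_t^2z+L_0z=F$ is given by the classical formula for radial waves in five dimensions:
\begin{equation}\label{kernel}
\Gamma F(t,r)=\frac12\iint_{|r-r'|<t-t'<r+r'}\mu\,F(t',r')\,dr'dt',\qquad\mu=\frac{r^2+r'^2-(t-t')^2}{2rr'}\in[-1,1].
\end{equation}
Its Laplace transform in time is the kernel of $R_\lambda$. We measure sources by their integrals along incoming rays:
\begin{equation}\label{crude}
\inc F(v)=\int_0^\infty|F(v-r,r)|\,dr,\qquad|\Gamma F(t,r)|\leq\frac12\int_{t-r}^{t+r}\inc F(v')\,dv' .
\end{equation}
In particular, let $k>1$ and $\sigma\geq1$. If $\inc F(v')\leq(v')^{-k}$ for $1\leq v'\leq t+r$, then
$$
|\Gamma F(t,r)|\lesssim\omega_k(t,r)=\frac{r}{t\,\sigma^{k-1}} .
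$$

Let $w$ be as in Theorem \ref{th:tail}. After a translation in time, $w$ is given for $t\geq t_0\geq1$ and vanishes for $\sigma\leq1$. The bound on the energy gives
\begin{equation}\label{apriori}
|w|\lesssim\min(r,\sigma)^{1/2}.
\end{equation}
By \eqref{transport}, the free wave with data $\vec w(t_0)$ is supported in $\{1\leq\sigma\leq2t_0\}$. For $t\geq t_1=3t_0$ and $r\leq1$, Duhamel's formula and \eqref{kernel} thus give
$$
|w(t,r)|\lesssim\int_0^\infty\min(r,r')\,(r')^{1/2}b(r')\,dr'\lesssim r(1+|\log r|).
$$
From now on, we take $t_1$ as initial time, and extend all sources by $0$ for $t<t_1$. Then $\inc{bw}$ is bounded, and
$$
w=w_F+\Gamma N(r,w),
$$
where the free wave $w_F$ is bounded and supported in $\{1\leq\sigma\leq2t_1\}$.

\begin{lemma}[Rigidity for ancient linear waves]\label{L:ancient}
Let $\CCC=\{t+r\leq0\}$. If $|z|\lesssim r$ and $z=\Gamma(V_0z)$ on $\CCC$, then $z=0$ on $\CCC$.
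\end{lemma}

\begin{proof}
The values of $\Gamma F$ on $\CCC$ only involve those of $F$ on $\CCC$. Let $\chi$ be Lipschitz, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Set $\zeta=\chi(\eps t)z$ and $e=\zeta-\Gamma(V_0\zeta)$ on $\CCC$, and $e=0$ elsewhere. Then $e$ is supported in $\{-2/\eps\leq t\leq0\}$, and by \eqref{kernel}
$$
|e(t,r)|\lesssim\eps\int_0^\infty\min(r,r')(r+r')\,V_0(r')\,r'\,dr'\lesssim\eps r .
$$
Hence $\|V_0e\|_{Y(\RR)}\lesssim\eps^{1/2}$.

Let $\tilde\zeta$ be the retarded solution of $\pa_t^2\tilde\zeta+L\tilde\zeta=V_0e$. The function $\delta=\indic_{\CCC}(\zeta-e-\tilde\zeta)$ vanishes for $t\leq-2/\eps$, and satisfies $\delta=\indic_{\CCC}\Gamma(V_0\delta)$. Applying \eqref{bw} and \eqref{XY} on successive short intervals gives $\delta=0$. By Lemma \ref{L:linearised},
$$
\|\indic_{\CCC}\zeta(\cdot,r)\|_{L^2(\RR)}\lesssim r\eps^{1/2}.
$$
It remains to let $\eps\to0$.
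\end{proof}

\begin{lemma}[Decay along incoming rays]\label{L:decay}
Let $k\in\{4,5\}$. Assume that $0\leq\tilde V(t,r)\lesssim\min(b(r),\sigma r^{-k})$ for $\sigma\geq1$, and that $\tilde V(t,r)\to V_0(r)$ as $t\to\infty$, for each $r$. Assume also that
$$
w=w^0+\Gamma(\tilde Vw),\qquad\inc{\tilde Vw^0}(v)\lesssim v^{-k}\quad\text{for large }v .
$$
Then $\inc{\tilde Vw}(v)\lesssim v^{-k}$, and therefore $|w-w^0|\lesssim\omega_k$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{The region of large $r$}. Let $z=\Gamma(\tilde Vw)$ and
$$
\Lambda(v)=\sup_{1\leq v'\leq v}(v')^k\inc{\tilde Vw}(v')<\infty .
$$
Then $|z|\lesssim\Lambda(t+r)\,\omega_k$. Fix $R\geq1$, and consider the ray $t+r=v$, for $v$ large. We distinguish three zones.
\begin{itemize}
\item If $\sigma\leq R$, then \eqref{apriori} gives $\tilde V|w|\lesssim R^{3/2}v^{-k}$.
\item If $\sigma\geq R$ and $r\geq v/4$, then $\tilde V|z|\lesssim\Lambda(v)\,\sigma^{2-k}v^{-k}$.
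\item If $R\leq r\leq v/4$, then $\tilde V|z|\lesssim\Lambda(v)\,r^{-2}v^{-k}$.
\end{itemize}
Integrating, and using the assumption on $w^0$,
\begin{equation}\label{far}
\inc{\indic_{r>R}\tilde Vw}(v)\lesssim\Big(\frac{\Lambda(v)}R+R^{5/2}\Big)v^{-k}.
\end{equation}

\medskip
\noindent\textbf{Step 2.} \emph{Contradiction argument}. Suppose that $\Lambda$ is unbounded. There are $v_j\to\infty$ such that $\Lambda_j=\Lambda(v_j)\to\infty$ and $v_j^k\inc{\tilde Vw}(v_j)\geq\Lambda_j/2$. Let
$$
z_j(t,r)=\Lambda_j^{-1}v_j^k\,z(v_j+t,r),\qquad(t,r)\in\CCC .
$$
On each bounded subset of $\CCC$ we have $|z_j|\leq Cr$ for large $j$, with $C$ independent of the subset. After extraction, $z_j/r$ converges locally weakly-$*$ in $L^\infty$ to a bounded function $z_\infty/r$. By \eqref{crude} and \eqref{far}, at each point of $\CCC$,
$$
z_j=\Gamma\big(\indic_{r<R}\tilde V(v_j+\cdot)\,z_j\big)+O(r/R)+o(1)\qquad\text{as }j\to\infty .
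$$
Letting $j\to\infty$ and then $R\to\infty$, we see that $z_j$ converges at every point of $\CCC$ to $\Gamma(V_0z_\infty)$, which is thus equal to $z_\infty$. By Lemma \ref{L:ancient}, this limit is $0$. On the other hand, \eqref{far} gives
$$
\frac12\leq C\int_0^Rb(r)\,|z_j(-r,r)|\,dr+\frac CR+o(1).
$$
The integral tends to $0$ by dominated convergence. For $R$ large, this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:tail}}

\noindent\textbf{Step 1.} \emph{A first decay estimate}. Take $k=4$, $w^0=w_F$ and $\tilde V=\int_0^1\pa_sN(r,\theta w)\,d\theta$. For $r\geq1$, \eqref{bdPsi} and \eqref{apriori} give $\tilde V\lesssim r^{-6}+w^2r^{-4}\lesssim\sigma r^{-4}$. The other assumptions of Lemma \ref{L:decay} follow from \eqref{bdN}, Theorem \ref{th:resolution} and the support of $w_F$. Therefore $w$ is bounded and, for large $t$,
\begin{equation}\label{decay4}
|w|\lesssim\omega_4\leq\sigma^{-3}.
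\end{equation}

\medskip
\noindent\textbf{Step 2.} \emph{Expansion near the light cone}. Since $w$ is bounded, $|M|\lesssim r^{-4}$. For large $t$ and $r\geq1$, the formulas \eqref{inout}, with initial time $t_1$, give $\beta=-\frac12Z^+(\sigma)+O(r^{-3})$. Both $Z^+$ and $w$ vanish for $\sigma\leq1$. Integrating $\pa_r(rw)=r\beta$ between $r$ and $t$, we obtain
\begin{equation}\label{expw}
w=f(\sigma)+\frac{f_1(\sigma)}r+O\Big(\frac\sigma{r^3}\Big),\qquad f(\sigma)=\frac12\int_0^\sigma Z^+,\quad f_1(\sigma)=\int_0^\sigma f .
\end{equation}
Thus $f$ is the radiation field of the statement. By \eqref{decay4}, $|f|\lesssim\sigma^{-3}$, and $f_1$ is bounded.

For bounded $s$ and large $r$, \eqref{asymptQ} gives $\Psi(r,s)-n\pi=sr^{-1}+qr^{-2}+O(r^{-3})$. By \eqref{defV}, it follows that $\pa_sN=4s^2r^{-4}+8qsr^{-5}+O(r^{-6})$. Hence $G=N(r,w)-V_0w$ satisfies
\begin{equation}\label{expG}
G=\frac{4w^3}{3r^4}+\frac{4qw^2}{r^5}+O\Big(\frac{|w|}{r^6}\Big).
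\end{equation}
Consider again a ray $t+r=v$, with $v$ large. On the part $r\leq v/4$, \eqref{bdN} and \eqref{decay4} give $|G|\lesssim w^2/r^2\lesssim v^{-8}$. The part where $r\geq v/4$ and $\sigma\geq v^{1/4}$ contributes $O(v^{-6})$ to $\inc G$, by \eqref{decay4} and \eqref{expG}. On the part $\sigma\leq v^{1/4}$, we insert \eqref{expw} in \eqref{expG}:
$$
G=\frac{A_4(\sigma)}{r^4}+\frac{A_5(\sigma)}{r^5}+O\Big(\frac1{\sigma^3r^6}\Big),\qquad A_4=\frac43f^3,\quad A_5=4f^2(f_1+q).
$$
Here $|A_4|\lesssim\sigma^{-9}$ and $|A_5|\lesssim\sigma^{-6}$. In particular $\inc G\lesssim v^{-4}$, so that $|\Gamma G|\lesssim\sigma^{-3}$.

\medskip
\noindent\textbf{Step 3.} \emph{The tail generated by $G$}. Let $t$ be large and $r\leq t/2$. In \eqref{kernel}, use the variables $\sigma'=t'-r'$ and $\xi=t'+r'-t\in(-r,r)$. With $T=t-\sigma'$, we have
$$
2r'=T+\xi,\qquad\mu=\frac{r^2+\xi T}{r(T+\xi)},\qquad dr'dt'=\frac12\,d\sigma'd\xi .
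$$
By Step 2 and \eqref{crude},
$$
\Gamma G(t,r)=\sum_{j=4,5}\int_1^{t/4}A_j(\sigma')\,I_j\,d\sigma'+O(rt^{-6}),\qquad I_j=\frac{2^{j-2}}r\int_{-r}^r\frac{r^2+\xi T}{(T+\xi)^{j+1}}\,d\xi .
$$
A Taylor expansion in $\xi/T$ gives
$$
I_j=2^{j-1}\Big(1-\frac{j+1}3\Big)\frac{r^2}{T^{j+1}}+O\Big(\frac{r^3}{T^{j+2}}\Big).
$$
For $j=4$ the coefficient is $-16/3$. Let $w^0=w_F+\Gamma G$. We have shown that $|w^0|\lesssim r\langle r\rangle t^{-5}$ for $r\leq t/2$, and that for each $r$
\begin{equation}\label{limw0}
\lim_{t\to\infty}t^5w^0(t,r)=\kappa r^2,\qquad\kappa=-\frac{64}9\int f^3d\sigma .
\end{equation}

\medskip
\noindent\textbf{Step 4.} \emph{Conclusion}. We have $w=w^0+\Gamma(V_0w)$. The bounds on $w^0$ obtained in Steps 2 and 3 give $\inc{V_0w^0}\lesssim v^{-5}$ for large $v$. Lemma \ref{L:decay}, with $k=5$ and $\tilde V=V_0$, yields $|w-w^0|\lesssim\omega_5$. Consequently
$$
\inc{\indic_{r>R}V_0w}(v)\lesssim R^{-3}v^{-5}+v^{-6}.
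$$
Let $T_j\to\infty$. We argue as in Step 2 of the proof of Lemma \ref{L:decay}, and use \eqref{limw0}. A subsequence of $T_j^5(w-w^0)(T_j+t,r)$ converges at every point of $\RR\times(0,\infty)$ to a function $z$ with
$$
|z|\lesssim r,\qquad z=\Gamma\big(V_0(\kappa r^2+z)\big).
$$
By Lemma \ref{L:ancient} and its translates in time, this problem has at most one solution. Hence $z$ depends neither on the sequence nor on $t$.

The function $\kappa r^2+z$ therefore solves $La=0$, vanishes at the origin, and equals $\kappa r^2+O(r)$ at infinity. By Proposition \ref{pr:static}, it is $\kappa\sqrt{g(r,Q)}\,\varphi_n$. Since $w=\sqrt{g(r,Q)}\,(\psi-Q)(1+o(1))$ at fixed $r$, the theorem is proved.\qed

\appendix
\section{Two computations}\label{A}

\begin{proof}[Proof of Lemma \ref{L:change}]
By the chain rule,
$$
\frac{\mathcal S(\psi)}{\sqrt g}=\pa_t(\sqrt g\,\pa_t\psi)-\pa_r(\sqrt g\,\pa_r\psi)-\frac r{\sqrt g}\pa_r\psi+\frac{\pa_yU}{\sqrt g}.
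$$
This remains true in the weak sense. Indeed $\mathcal S(\psi)\in H^{-1}_{\rm loc}+L^1_{\rm loc}$ can be tested against continuous $H^1$ functions with compact support, and multiplication by $g(r,\psi)^{\pm1/2}$ preserves this class.

Let $\Phi=\int_0^\psi\sqrt g\,dy$. Since $\pa_r\sqrt g=r/\sqrt g$ and $\pa_r^2\sqrt g=hg^{-3/2}$ at fixed $y$, we obtain
$$
\frac{\mathcal S(\psi)}{\sqrt g}=\pa_t^2\Phi-\pa_r^2\Phi+\mathcal F(r,\psi),\qquad\mathcal F(r,y)=\frac{\pa_yU}{\sqrt g}+\int_0^yhg^{-3/2}\,dy' .
$$
We have $\pa_yU=\pa_yh\,(2r^2+h)/(4r^2)$, $(\pa_yh)^2=4h(2-h)$ and $\pa_y^2h=4(1-h)$. Therefore
\begin{align*}
r^2g^{3/2}\,\pa_y\mathcal F&=(1-h)(2r^2+h)g+\frac12h^2(2-h)+hr^2\\
&=2g^2-h(2g-h)g-\frac12h^3 .
\end{align*}
In other words, $\pa_y\mathcal F=(2r^{-2}-V)\sqrt g$. Subtracting the identities for $\psi$ and $\tilde\psi$ gives the result.
\end{proof}

\begin{proof}[Proof of Claim \ref{Cl:bounds}]
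Let $\Theta(y)=\int_0^y|\sin y'|^3dy'$. By the Cauchy--Schwarz inequality,
$$
\int_0^r|\pa_\rho\Theta(\psi_0)|\,d\rho\leq r\Big(\int\frac{\sin^4\psi_0}{\rho^2}\,d\rho\Big)^{1/2}\Big(\int\sin^2\psi_0\,(\psi_0')^2d\rho\Big)^{1/2}\lesssim rE_0 .
$$
Hence $\psi_0$ has a limit at $0$, which lies in $\pi\ZZ$ because $\sin^4\psi_0/r^2$ is integrable. The first bound follows, since $|\Theta(y)|\approx\min(y^4,|y|)$.

Next, $\int_r^\infty|\psi_0'|\,d\rho\leq(2E_0/r)^{1/2}$. This gives the limit at infinity and the second bound. The limit lies in $\pi\ZZ$ because $\sin^2\psi_0$ is integrable. The last bound is Hardy's inequality $\int(\psi_0-\psi_0(\infty))^2dr\leq4\int r^2(\psi_0')^2dr$.
\end{proof}

\end{document}
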